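\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\ring}{{\mathfrak o}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\vol}{{\mathfrak v}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}

\begin{document}

\title{A fifteen theorem in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A positive definite integral lattice is $n$-universal if it represents every such lattice of rank $n$. A finite test for $n$-universality is known to exist for each $n$, but an explicit one has been available only for $n = 1, 2, 8$. We give one for every $n \geq 26$: it is enough to represent the lattices whose duals have minimum greater than $1/2$. The constant $1/2$ is best possible for large $n$. For even lattices the same test works when $n \geq 32$, which gives a higher rank analogue of the 290-Theorem. Both tests extend to totally real number fields $F$, where they hold for all but finitely many pairs $(F, n)$ with $n \geq 4$ and $n \geq 8$, respectively.
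\end{abstract}

\maketitle

\section{Introduction}

A positive definite integral $\z$-lattice $L$ {\em represents} another one, $M$, if there is an isometric embedding of $M$ into $L$. We call $L$ {\em $n$-universal} if it represents all positive definite integral lattices of rank $n$. A set of lattices of rank $n$ is an {\em $n$-universality criterion set} if every lattice that represents all of its members is $n$-universal. The prototype is the Fifteen Theorem of Conway and Schneeberger \cite{bh, co}, according to which a lattice is $1$-universal once it represents the positive integers up to 15. For integer-valued quadratic forms, Bhargava and Hanke \cite{bhh} obtained the same statement with 290 in place of 15. After scaling by 2, integer-valued forms become even lattices. Accordingly, an even lattice is called {\em even $n$-universal} if it represents all positive definite even lattices of rank $n$.

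Kim, Kim, and Oh \cite{kko2} proved that a finite criterion set exists for every $n$. Their proof does not produce the set, and the problem of finding one has been solved in very few cases. The same authors \cite{kko1} settled $n = 2$, and Oh \cite{oh} showed that $\{I_8, E_8\}$ is a criterion set for $n = 8$. As far as we know, $n = 1, 2, 8$ are still the only ranks with an explicit criterion set in the literature; see \cite{ekk} and \cite{klo}. For general $n$, the known results go in other directions. Certain lattices must occur in every criterion set, so that criterion sets are large \cite{ko, pvyy}, and minimal criterion sets are not unique when $n \geq 9$ \cite{klo}.

In Section \ref{roots} we will solve the problem for all $n \geq 26$. The answer is expressed in terms of the dual lattice $M^\#$ and its minimum $\min(M^\#)$, the least value of the quadratic form on its nonzero vectors.

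\begin{thm} \label{main}
Let $L$ be a positive definite integral $\z$-lattice.
\begin{enumerate}
\item[(1)] If $n \geq 26$, then $L$ is $n$-universal if and only if it represents every integral lattice $M$ of rank at most $n$ with $\min(M^\#) > \frac12$.
\item[(2)] If $n \geq 32$ and $L$ is even, then $L$ is even $n$-universal if and only if it represents every even lattice $M$ of rank at most $n$ with $\min(M^\#) > \frac12$.
\end{enumerate}
\end{thm}

There are only finitely many such $M$ up to isometry, and they can be listed. In (1) it is enough to use those of rank exactly $n$, because adding an orthogonal summand $I_k$ preserves the condition on the dual. In the following consequence, $\gamma_n$ is the Hermite constant.

\begin{cor} \label{size}
For $n \geq 26$, the lattices of rank $n$ and determinant less than $(2\gamma_n)^n$ form an $n$-universality criterion set. So do the lattices of rank $n$ having a Gram matrix with entries of absolute value at most $n^3/2$. The least cardinality $c(n)$ of an $n$-universality criterion set satisfies
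$$\left(\tfrac14 - o(1)\right) n^2 \log n \leq \log c(n) \leq \left(\tfrac32 + o(1)\right) n^2 \log n.$$
\end{cor}

Thus the analogue of the number 15 grows at most polynomially with the rank. The lower bound for $c(n)$ follows from a known argument (compare \cite{pvyy}), and we include it to show that the upper bound has the right order. In Section \ref{sharpness} we will see that the number $\frac12$ cannot be replaced by a larger constant.

\begin{thm} \label{sharp}
Let $\theta > \frac12$. For every sufficiently large $n$, there is an integral $\z$-lattice which represents all integral lattices $M$ of rank at most $n$ with $\min(M^\#) \geq \theta$ and is not $n$-universal. The same is true for even lattices and even $n$-universality.
\end{thm}

The definitions above make sense for totally positive definite lattices over the ring of integers $\ring$ of a totally real number field $F$. Chan and Oh \cite{cho} showed that finite criterion sets exist in this setting too. The work on explicit criteria has concentrated on $n = 1$, for which we refer to \cite{kmvy} and \cite{kr}. We call an integral $\ring$-lattice $M$ {\em basic} if, for every nonzero $y \in M^\#$, some conjugate of $Q(y)$ is greater than $\frac12$. Over $\z$ this is the condition in Theorem \ref{main}. The final section is devoted to the proof of the following theorem.

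\begin{thm} \label{fields}
Let $F$ run over the totally real number fields.
\begin{enumerate}
\item[(1)] For all but finitely many pairs $(F, n)$ with $n \geq 4$, an integral $\ring$-lattice is $n$-universal if and only if it represents every basic lattice of rank at most $n$.
\item[(2)] For all but finitely many pairs $(F, n)$ with $n \geq 8$, an even $\ring$-lattice is even $n$-universal if and only if it represents every even basic lattice of rank at most $n$.
\end{enumerate}
In neither case is there an exception with $n \geq 400$ or with $[F : \q] \geq 300$.
\end{thm}

Our starting point is an observation of Mordell \cite{mo}: a short vector of the dual lattice allows one to subtract the square of a linear form from a positive definite form. By rounding a linear program, we show that subtracting $O(n^2[F:\q])$ doubled squares always leaves a basic lattice, however large the original determinant is. To put these squares back we need that many mutually orthogonal vectors of norm 2. They are supplied by the unimodular lattices, all of which are basic. Unimodular summands are used in a similar way in \cite{ekk, oh, pvyy}.

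We fix some notation for the rest of the paper. The field $F$ is totally real, of degree $d$ and discriminant $D$. A lattice is a finitely generated torsion-free $\ring$-module, not necessarily free, with a totally positive definite quadratic map $Q$. We write $B$ for the bilinear form with $B(x,x) = Q(x)$. A lattice $M$ is {\em integral} if $B(M, M) \subseteq \ring$, {\em even} if $Q(M) \subseteq 2\ring$, and {\em unimodular} if it equals $M^\# = \{y \in FM : B(y, M) \subseteq \ring\}$. Its volume ideal is $\vol M$, and $\Nm$ and $\Tr$ are the absolute norm and trace. A {\em root} is a vector $r$ with $Q(r) = 2$. For an integral lattice $L$, we let $R(L)$ be the number of its roots and $\rho(L)$ the largest number of mutually orthogonal roots. Our general reference for lattices is \cite{om}.

\section{Basic Lattices} \label{basic}

The results of this section hold over any $F$. We first check that our tests are finite.

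\begin{lem} \label{finite}
Every unimodular lattice is basic. For each $k$, there are only finitely many isometry classes of basic lattices of rank $k$.
\end{lem}
\begin{proof}
The first assertion holds because a totally positive algebraic integer has a conjugate which is at least 1.

Let $M$ be basic of rank $k$. In the Euclidean space $\bigoplus_\sigma M \otimes_\sigma \rr$, where $\sigma$ runs over the real embeddings of $F$, the lattice $M^\#$ has covolume $D^{k/2}\Nm(\vol M)^{-1/2}$. It has no nonzero point in the product of the $d$ balls of radius $2^{-1/2}$. Minkowski's convex body theorem gives
$$\Nm(\vol M) \leq D^k \left(8^k \omega_k^{-2}\right)^d,$$
where $\omega_k$ is the volume of the unit ball of $\rr^k$. Integral lattices of given rank and volume fall into finitely many classes; see \cite[\S 103]{om}.
\end{proof}

The next lemma is the main step. Its proof is modelled on the rounding argument that Cook, Fonlupt, and Schrijver \cite{cfs} used for Hilbert bases.

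\begin{lem} \label{squares}
Let $M$ be an integral lattice of rank $n$, and put $N = dn(n+1)/2$. There is a basic lattice $M_0$ of rank at most $n$, possibly zero, such that $M$ is represented by
$$M_0 \perp \underbrace{\langle 2 \rangle \perp \cdots \perp \langle 2 \rangle}_{5N}.$$
If $M$ is even, then $M_0$ can be chosen even.
\end{lem}
\begin{proof}
Every $\ell \in M^* = \operatorname{Hom}_\ring(M, \ring)$ is of the form $B(\,\cdot\,, y_\ell)$ with $y_\ell \in M^\#$. Consider finitely supported families $t = (t_\ell)$ of nonnegative real numbers, indexed by the nonzero elements of $M^*$, and put $\vert t \vert = \sum t_\ell$. Call $t$ {\em admissible} if, for every real embedding $\sigma$, the form
$$Q^\sigma - 2\sum_\ell t_\ell\, (\ell^\sigma)^2$$
is positive semidefinite on $M \otimes_\sigma \rr$. Take the trace of this form in an orthonormal basis for $Q^\sigma$ and sum over $\sigma$. For admissible $t$ this gives $2\sum t_\ell \Tr Q(y_\ell) \leq nd$. Since $\Tr Q$ has a positive minimum on the nonzero vectors of $M^\#$, the supremum $\tau$ of $\vert t \vert$ over all admissible $t$ is finite.

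Choose an admissible $t$ with $\vert t \vert > \tau - 1$. Consider the nonnegative families $t'$ whose support lies in that of $t$ and which satisfy
$$\sum_\ell t'_\ell\, (\ell^\sigma)^2 = \sum_\ell t_\ell\, (\ell^\sigma)^2 \quad \mbox{ for all } \sigma.$$
They are all admissible, and they form a bounded polytope cut out of an orthant by $N$ linear equations. The function $\vert t' \vert$ attains its maximum at a vertex, and a vertex has at most $N$ nonzero coordinates. So we may assume that the support of $t$ has at most $N$ elements.

The family $a = (\lfloor t_\ell \rfloor)$ is admissible, and $\vert a \vert > \tau - N - 1$. Among the admissible families $b$ of integers with $b_\ell \geq a_\ell$ for all $\ell$, choose one for which $\vert b \vert$ is largest. Then $\vert b \vert - \vert a \vert \leq N$ because $\vert b \vert \leq \tau$. By Lagrange's theorem, each of the at most $N$ nonzero terms $a_\ell \ell^2$ is a sum of four squares of integer multiples of $\ell$. Therefore
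$$\sum_\ell b_\ell\, \ell^2 = \ell_1^2 + \cdots + \ell_{5N}^2$$
for suitable $\ell_i \in M^*$, some of which may be zero.

Let $Q_0 = Q - 2\sum \ell_i^2$. This form is totally positive semidefinite, its bilinear form $B_0$ is $\ring$-valued on $M$, and it is even if $Q$ is. Hence it makes the quotient $M_0$ of $M$ by the radical of $B_0$ into an integral lattice. The map
$$x \longmapsto (\bar{x}, \ell_1(x), \ldots, \ell_{5N}(x))$$
is the required representation.

Suppose that $M_0$ is not basic, and let $y \in M_0^\#$ be a nonzero vector such that every conjugate of $Q_0(y)$ is at most $\frac12$. Then $\ell(x) = B_0(\bar{x}, y)$ defines a nonzero element of $M^*$. By the Cauchy--Schwarz inequality, $Q_0 - 2\ell^2$ is totally positive semidefinite. So $b_\ell$ can be increased by 1, contrary to the choice of $b$.
\end{proof}

\begin{lem} \label{bessel}
Let $M_0$ be a basic sublattice, of rank at most $n$, of an integral lattice $L$. In any set of mutually orthogonal roots of $L$, all but at most $4nd$ are orthogonal to $M_0$.
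\end{lem}
\begin{proof}
Let $r_1, \ldots, r_k$ be the roots, let $P$ be the orthogonal projection of $FL$ onto $FM_0$, and put $y_i = Pr_i$. Then $y_i \in M_0^\#$ since $L$ is integral. At each real embedding $\sigma$ the vectors $r_i/\sqrt{2}$ are orthonormal, and hence
$$\frac12 \sum_i Q(y_i)^\sigma = \frac12 \sum_i B(Pr_i, r_i)^\sigma \leq \operatorname{tr} P \leq n.$$
Thus $\sum_i \Tr Q(y_i) \leq 2nd$. As $M_0$ is basic, each nonzero $y_i$ contributes more than $\frac12$ to this sum.
\end{proof}

From now on we put
\begin{equation} \label{rho0}
\rho_0 = 5N + 4nd = \frac{dn(5n + 13)}{2}.
\end{equation}

\begin{prop} \label{reduction}
Let $L$ be an integral lattice with $\rho(L) \geq \rho_0$. If $L$ represents every basic lattice of rank at most $n$, then it is $n$-universal. If $L$ represents every even basic lattice of rank at most $n$, then it represents every even lattice of rank $n$.
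\end{prop}
\begin{proof}
Given $M$ of rank $n$, take $M_0$ as in Lemma \ref{squares}. By hypothesis we may regard $M_0$ as a sublattice of $L$. By Lemma \ref{bessel}, its orthogonal complement in $L$ contains $5N$ mutually orthogonal roots. Hence $L$ represents $M$.
\end{proof}

The ``only if" parts of Theorems \ref{main} and \ref{fields} are clear. In view of Lemma \ref{finite} and Proposition \ref{reduction}, the converses will follow once we know that $\rho(L) \geq \rho_0$ whenever $L$ represents all unimodular, respectively all even unimodular, lattices of rank at most $n$.

\section{Orthogonal Roots} \label{roots}

We have two ways of finding orthogonal roots. The first one uses indecomposable lattices.

\begin{lem} \label{components}
Suppose that an integral lattice $L$ represents $s$ pairwise nonisometric indecomposable unimodular lattices, each of which has a root. Then $\rho(L) \geq s$.
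\end{lem}
\begin{proof}
A unimodular sublattice of $L$ is an orthogonal summand \cite[82:15]{om}, and the splitting of $L$ into indecomposable sublattices is unique \cite[105:1]{om}. So the images of the $s$ lattices are distinct components of $L$, and we take one root from each.
\end{proof}

The second way is to count all the roots. It is wasteful, but it is enough when either $n$ or $d$ is large.

\begin{lem} \label{coxeter}
For every integral lattice $L$,
$$R(L) \leq 2\rho(L) \max\{4\rho(L),\, 30,\, 4d^2\}.$$
\end{lem}
\begin{proof}
For each root $r$, the reflection $x \mapsto x - B(x, r)r$ preserves $L$. Under a fixed real embedding, the roots of $L$ therefore form the root system of a finite reflection group. We use the classification of these groups \cite[Chapters 2 and 3]{hu}. The Coxeter graph is a forest, so at least half of the simple roots are mutually orthogonal. Hence the rank of the root system is at most $2\rho(L)$.

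An irreducible component of rank $a$ and Coxeter number $h$ has $ah$ roots, and $h \leq \max\{2a, 30\}$ unless the component is dihedral. In the dihedral case the inner product of the two simple roots is $-2\cos(\pi/h)$. This number has degree at most $d$, so $\sqrt{h} \leq \phi(2h) \leq 2d$, where $\phi$ is Euler's function. Summing over the components gives the lemma.
\end{proof}

\begin{lem} \label{codes}
Let $L$ be an integral lattice.
\begin{enumerate}
\item[(1)] If $L$ represents all unimodular lattices of rank $4$, then $R(L) \geq 2^{d/4}$.
\item[(2)] If $m$ is a positive multiple of $8$ and $L$ represents all even unimodular lattices of rank $m$, then $R(L) \geq 2^{d(m-6)/8}$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $m = 4$ in (1). Equip $F^m$ with $B(x, y) = \frac12\, x \cdot y$, and let $A = 2\ring^m$. This lattice has an orthogonal basis of roots. Suppose that $U$ is a unimodular lattice on $F^m$ containing $A$, and that $\varphi : F^m \to FL$ is an isometric embedding with $\varphi(U) \subseteq L$. Then $\varphi(U)$ splits $L$, and so $U = \varphi^{-1}(L)$. Since $\varphi$ is determined by the images of the $m$ basis roots, $L$ represents at most $R(L)^m$ such lattices $U$, counted as subsets of $F^m$.

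To construct them, take $g_1, \ldots, g_{m/2} \in \ring^m$ whose reductions are linearly independent over $\ring/2\ring$ and which satisfy $g_i \cdot g_j \in 2\ring$ for all $i$ and $j$. Then $U = A + \sum \ring g_i$ is integral. It is unimodular because $[U : A]^2 = 2^{dm} = \Nm(\vol A)$, and it is even if $g_i \cdot g_i \in 4\ring$ for all $i$.

For (1), take $g_1 = (1,1,1,1)$ and $g_2 = (0, 1, a, 1 + a)$ with $a \in \ring$. Distinct classes of $a$ modulo 2 give distinct lattices, so $R(L)^4 \geq 2^d$.

For (2), let $k = m/2 - 1$ and $u = (1, \ldots, 1)$. The vectors of even weight in $\mathbb F_2^m$, taken modulo $u$, form a nondegenerate quadratic space of dimension $2k$, the quadratic form being half the weight modulo 2. The sum of $m/8$ extended Hamming codes gives a totally singular subspace of dimension $k$, so this space is hyperbolic. Lift a hyperbolic basis to vectors $e_1, \ldots, e_k, f_1, \ldots, f_k \in \{0,1\}^m$. Their weights are divisible by 4, the products $e_i \cdot f_i$ are odd, and all other products among them and $u$ are even.

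Given a skew-symmetric $k \times k$ matrix $(a_{ij})$ over $\ring$, put
$$g_i = e_i + \sum_j a_{ij} f_j \quad (1 \leq i \leq k), \qquad g_{k+1} = u.$$
For $i, j \leq k$ we have $g_i \cdot g_j \equiv a_{ij} + a_{ji} = 0$ mod 2 and $g_i \cdot g_i \equiv 2a_{ii} = 0$ mod 4. Also, $g_i \cdot u \in 2\ring$ and $u \cdot u \in 4\ring$. So $U$ is even unimodular, and it determines $(a_{ij})$ modulo 2. Therefore $R(L)^m \geq 2^{dk(k-1)/2}$. Finally, $k(k-1)/2 = (m-2)(m-4)/8 \geq m(m-6)/8$.
\end{proof}

\begin{prop} \label{large}
Assume that $n \geq 400$ or $d \geq 300$. Let $L$ be an integral lattice. Suppose that either $n \geq 4$ and $L$ represents all unimodular lattices of rank at most $n$, or $n \geq 8$ and $L$ represents all even ones. Then $\rho(L) \geq \rho_0$.
\end{prop}
\begin{proof}
Suppose that $\rho(L) < \rho_0$. Since $\rho_0 \geq 66d$, Lemma \ref{coxeter} gives $R(L) \leq 8d\rho_0^2$. Apply Lemma \ref{codes}(1) if $n < 8$, and Lemma \ref{codes}(2) with $m = 8\lfloor n/8 \rfloor$ otherwise. We obtain
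\begin{equation} \label{compare}
2^{d \max\{2,\, n - 13\}/8} \leq R(L) \leq 2d^3n^2(5n + 13)^2.
\end{equation}
At $n = 400$ and $d = 1$ the left side exceeds $10^{14}$, while the right side is less than $2 \cdot 10^{12}$. For $n \geq 400$ the ratio of the left side to the right side increases with both $n$ and $d$. So (\ref{compare}) forces $n < 400$. But then it implies $2^{d/4} < 2 \cdot 10^{12} d^3$, which is false for $d \geq 300$.
\end{proof}

Over $\z$, the remaining ranks can be treated with known facts about unimodular lattices.

\begin{proof}[Proof of Theorem \ref{main}]
Here $d = 1$. By Propositions \ref{reduction} and \ref{large}, we may assume that $n < 400$, and it suffices to show that $\rho(L) \geq \rho_0$.

Suppose first that $n \geq 32$. In both parts of the theorem, $L$ represents all even unimodular lattices $U$ of rank 32. Their mass $\sum 1/\vert O(U) \vert$ is greater than $4 \cdot 10^7$ \cite[Chapter 16]{cs}. By Siegel's theorem \cite{si}, the weighted average of their theta series is the Eisenstein series $1 + \frac{16320}{3617}q + \cdots$ of weight 16. Hence
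$$\sum_U \frac{R(U)}{\vert O(U) \vert} > \frac{16320}{3617} \cdot 4 \cdot 10^7 > 1.8 \cdot 10^8.$$
Each term is at most 1, because the roots of $U$ give $R(U)/2$ distinct isometries of determinant $-1$. Only 25 of the lattices $U$ are decomposable: the sums of $E_8$ with the 24 even unimodular lattices of rank 24, and $D_{16}^+ \perp D_{16}^+$. Lemma \ref{components} now gives $\rho(L) > 10^8 > \rho_0$.

It remains to prove (1) for $26 \leq n \leq 31$. Let $x_k$ be the number of classes of unimodular lattices of rank $k$. Removing the summands $I_1$, we see that $x_k$ is also the number of classes of unimodular lattices of rank at most $k$ with no vector of norm 1, the zero lattice included. We use the values
$$x_7 = 1, \quad x_{13} = 3, \quad x_{19} = 16, \quad x_{26} = 2566, \quad x_{27} = 17059,$$
the last two of which are due to Chenevier \cite[Theorem A]{ch}. We also use the fact that exactly seven nonzero unimodular lattices of rank at most 27 have minimum greater than 2. All these data are collected in \cite[\S 1.1]{ch}.

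A decomposable unimodular lattice of rank at most 27 with no vector of norm 1 is a sum $U_1 \perp U_2$, where $U_1$ has rank between 8 and 13 and $U_2$ has rank between 8 and 19. There are at most $2 \cdot 15 = 30$ such sums. So, for $k = 26$ or $27$, at least $x_k - 38$ indecomposable unimodular lattices of rank at most $k$ have a root. By Lemma \ref{components},
$$\rho(L) \geq 2528 > 1859 = \rho_0 \quad \mbox{ if } n = 26,$$
and $\rho(L) \geq 17021 > 2604 \geq \rho_0$ if $27 \leq n \leq 31$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{size}]
As noted in the introduction, the basic lattices $M$ of rank exactly $n$ form a criterion set. For these, $\frac12 < \min(M^\#) \leq \gamma_n (\det M)^{-1/n}$, which proves the first assertion.

Let $\mu_n$ be the last successive minimum of $Q$ on $M$. Banaszczyk's transference theorem \cite{ba} states that $\mu_n \min(M^\#) \leq n^2$, and so $\mu_n < 2n^2$. Moreover, $M$ has a basis on which $Q$ takes values at most $\max\{1, n/4\}\mu_n$ \cite[Chapter 7]{mg}. The entries of the corresponding Gram matrix have absolute value at most $n^3/2$. In particular, $c(n) \leq (n^3 + 1)^{n(n+1)/2}$.

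For the lower bound, let $m = 8\lfloor n/8 \rfloor$. The orthogonal sum of the members of a finite criterion set is $n$-universal. As in Lemma \ref{components}, each indecomposable even unimodular lattice of rank $m$ is then a component of some member. No member has two such components, since $2m > n$. The mass of the even unimodular lattices of rank $m$ is $\exp((\frac14 + o(1))m^2 \log m)$ by the mass formula. Bannai \cite{bn} showed that the lattices with $O(U) = \{\pm 1\}$ account for a proportion $1 - o(1)$ of this mass. These lattices are indecomposable, and the bound follows.
\end{proof}

\section{Optimality of the Constant} \label{sharpness}

In this section $F = \q$. The lattices that escape a weaker test will be obtained by adjoining one vector to the root lattice $A_{n-1}$. Their determinants are provided by a simple sieve.

\begin{lem} \label{sieve}
Let $\kappa \in \{1, -1\}$ and $0 < \epsilon < 1$. For every sufficiently large $n$, there is a positive integer $p$ prime to $n$ such that $\Delta = p^2 + \kappa n$ is squarefree and $(2 - \epsilon)n < \Delta < 2n$. If $\kappa n \not\equiv 3$ mod $4$, then $p$ can be chosen odd.
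\end{lem}
\begin{proof}
The inequalities confine $p$ to an interval of length $H \asymp \sqrt{n}$, the implied constants depending on $\epsilon$. We require $p$ to be even if $\kappa n \equiv 3$ mod 4, and odd otherwise. This ensures that $4 \nmid \Delta$. Let $q$ be an odd prime and let $p$ be prime to $n$. The condition $q^2 \mid \Delta$ is impossible if $q \mid n$. Otherwise it puts $p$ in one of at most two classes modulo $q^2$.

Let $Y = (\log\log n)^2$, and let $\omega(n)$ be the number of prime divisors of $n$. Count the $p$ in our interval which have the required parity, are prime to $n$, and satisfy $q^2 \nmid \Delta$ for all odd primes $q \leq Y$. By inclusion--exclusion, their number is at least
$$\frac{H}{2} \cdot \frac{\phi(n)}{n} \prod_{q > 2} \left(1 - \frac{2}{q^2}\right) - O\left(2^{\omega(n)}3^Y\right) \gg \frac{\sqrt{n}}{\log\log n}.$$
The number of these $p$ for which $q^2 \mid \Delta$ for some prime $q > Y$ is at most
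$$\sum_{Y < q < \sqrt{2n}} 2\left(\frac{H}{q^2} + 1\right) \ll \frac{\sqrt{n}}{Y} + \frac{\sqrt{n}}{\log n},$$
which is of smaller order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose $0 < \epsilon < 1$ with $1/(2 - \epsilon) \leq \theta$. For the first assertion let $\kappa = 1$. For the assertion on even lattices, choose $\kappa$ so that $\kappa n \not\equiv 3$ mod 4. Take $p$ and $\Delta$ from Lemma \ref{sieve}, with $p$ odd in the even case. Put
$$\ell(x) = \frac{x_1 + \cdots + x_n}{p}, \qquad \Lambda = \{x \in \z^n : \ell(x) \in \z\},$$
and let $M$ be $\Lambda$ with the quadratic form $Q(x) = x \cdot x + \kappa\ell(x)^2$. This form is integral, and it is even when $p$ is odd. The kernel of the surjection $\ell : M \to \z$ is $A_{n-1}$. The vector $u = (1, \ldots, 1) \in \q M$ is orthogonal to this kernel, and
\begin{equation} \label{axis}
Q(u) = \frac{n\Delta}{p^2} = \frac{\Delta}{n}\,\ell(u)^2.
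\end{equation}
It follows that $M$ is positive definite, of determinant $p^2(1 + \kappa n/p^2) = \Delta$. It also follows that the vector of $M^\#$ corresponding to $\ell$ has norm $n/\Delta$. In particular, $\min(M^\#) < \theta$.

We now define a lattice $L$. In the even case, let $L$ be the orthogonal sum of all even lattices $K$ of rank at most $n$ with $\min(K^\#) \geq \theta$, one from each class. In the other case, let $L$ be the orthogonal sum of $I_n$ and all integral lattices $K$ of rank at most $n$ such that
$$\min(K) \geq 2, \quad \min(K^\#) \geq \theta, \quad K \mbox{ is not isometric to a rank $n$ sublattice of } I_n.$$
Both sums are finite by Lemma \ref{finite}. Every integral lattice is of the form $I_j \perp K$, where $K$ has no vector of norm 1. Hence $L$ represents all the lattices named in the theorem. We will show that it does not represent $M$.

Suppose that $\varphi : M \to L$ is a representation. Every root of $L$ lies in one of the listed summands. Since the Dynkin diagram of $A_{n-1}$ is connected, $\varphi(A_{n-1})$ lies in a single summand $C$. Therefore
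$$\varphi(x) = \psi(x) + \ell(x)w,$$
where $\psi : M \to C$ is linear and $w$ belongs to the sum of the other summands. Evaluating at $u$ and using (\ref{axis}), we find that $Q(w) \leq \Delta/n < 2$.

If $w = 0$, then $M$ embeds in $C$, whose rank is at most $n$. As $\Delta$ is squarefree, this forces $C \cong M$. But no summand of $L$ is isometric to $M$, because $\Delta > 1$ and $\min(M^\#) < \theta$. This settles the even case.

In the other case we are left with $Q(w) = 1$. Then $w \in I_n$, so $C$ is one of the lattices $K$, and $Q(\psi(x)) = x \cdot x$. Thus $K$ is isometric to an integral overlattice of $\Lambda$, the latter being regarded now as a sublattice of $I_n$. The group $\Lambda^\#/\Lambda$ has order $p^2$. It is cyclic, because $u/p$ has order $p^2$ in it when $\gcd(p, n) = 1$. The index of $\Lambda$ in an integral overlattice divides $p$, and the only subgroup of order $p$ in $\Lambda^\#/\Lambda$ is $I_n/\Lambda$. So $K$ is isometric to a rank $n$ sublattice of $I_n$, which was excluded.
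\end{proof}

\section{Totally Real Number Fields} \label{numberfields}

Proposition \ref{large} takes care of the fields of large degree. We now fix $d$ and let $D$ grow. In this section, implied constants depend only on $d$, on the ranks involved, and on an arbitrary $\epsilon > 0$. We write $h(K)$ for the number of classes in the genus of a lattice $K$.

\begin{lem} \label{mass}
Let $K$ be an integral lattice of rank $k$ whose volume divides $2\ring$. Then $h(K) \ll D^{k(k-1)/4 + \epsilon}$. If $k \geq 3$, then also $h(K) \gg D^{k(k-1)/4}$.
\end{lem}
\begin{proof}
If $k = 1$, then $h(K) = 1$. Let $k \geq 2$. The isometry group of a lattice of rank $k$ is a finite subgroup of $\text{GL}_{kd}(\z)$, and so it has bounded order. Siegel's mass formula \cite{si} therefore gives
$$h(K) \asymp D^{k(k-1)/4}\, \Nm(\vol K)^{(k+1)/2} \prod_\p \alpha_\p^{-1},$$
where the $\alpha_\p$ are the normalized local densities. There are only finitely many extensions of $\q_2$ of degree at most $d$. Over each of them there are only finitely many classes of integral lattices of rank $k$ with volume dividing 2. So the dyadic factors are bounded above and below by positive constants.

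At a nondyadic prime $K_\p$ is unimodular, and
$$\alpha_\p = \beta_\p \prod_{1 \leq j < k/2} \left(1 - \Nm\p^{-2j}\right).$$
Here $\beta_\p = 1$ if $k$ is odd. If $k$ is even, then $\beta_\p = 1 - \chi(\p)\Nm\p^{-k/2}$, where $\chi$ is the character attached to the square class of $(-1)^{k/2}\det K$. For $k \geq 3$ the product of these $\alpha_\p$ lies between $\zeta(2)^{-kd}$ and $\zeta(2)^{kd}$. For $k = 2$ its inverse is $\asymp L(1, \chi)$. In that case $\chi$ is nontrivial and unramified at the nondyadic primes. Its conductor then has bounded norm, and $L(1, \chi) \ll D^\epsilon$.
\end{proof}

Indecomposable unimodular lattices over number fields are also counted by means of the mass formula in \cite{pvyy}. We need such lattices to contain a root, and we arrange this by varying the orthogonal complement of a root.

\begin{prop} \label{many}
Let $U$ be $I_4 \otimes \ring$ or $E_8 \otimes \ring$. If $D$ is sufficiently large in terms of $d$, then $\gen(U)$ contains $\gg D^{3/2}$ classes of indecomposable lattices with a root.
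\end{prop}
\begin{proof}
Let $r$ be a root of $I_4$ or $E_8$, and let $T$ be its orthogonal complement in $U$. Then $B(r, U) = \ring$, and $T$ has volume $2\ring$ and rank $k = 3$ or $7$.

We first count the decomposable classes $K_1 \perp K_2$ in $\gen(T)$. Let $a$ and $b$ be the ranks of $K_1$ and $K_2$, so that $a + b = k$ and $ab \geq 2$. The volumes of $K_1$ and $K_2$ divide $2\ring$. Hence the determinant of $FK_1$ lies in the group of square classes of $F^\times$ having even order at every nondyadic prime. This group has order at most $4^d h_F \ll D^{1/2 + \epsilon}$, where $h_F$ is the class number of $F$. The determinant of $FK_1$ determines that of $FK_2$. Once the rank and the determinant of $K_i$ are given, its nondyadic completions are determined, and its dyadic completions have a bounded number of possibilities. So there are boundedly many choices for the genus of $K_i$. By Lemma \ref{mass}, the number of decomposable classes with the given $a$ and $b$ is
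$$\ll D^{\frac12 + \frac{a(a-1)}{4} + \frac{b(b-1)}{4} + \epsilon} = D^{\frac{k(k-1)}{4} - \frac{ab - 1}{2} + \epsilon} \leq D^{\frac{k(k-1)}{4} - \frac12 + \epsilon}.$$
Since $h(T) \gg D^{k(k-1)/4}$, the genus of $T$ contains $\gg D^{3/2}$ indecomposable classes when $D$ is large.

Let $T' \in \gen(T)$ be indecomposable. Write $T'_\p = \sigma_\p T_\p$ with $\sigma_\p \in O(F_\p T)$ and $\sigma_\p = 1$ for almost all $\p$. Extend $\sigma_\p$ to $F_\p U$ by letting it fix $r$, and let $U'$ be the lattice with $U'_\p = \sigma_\p U_\p$ for all $\p$. Then $U' \in \gen(U)$, $r \in U'$, and $B(r, U') = \ring$. Moreover, $T'$ is the orthogonal complement of $r$ in $U'$.

We claim that $U'$ is indecomposable. Suppose that $U' = U_1 \perp U_2$ with both summands nonzero, and write $r = r_1 + r_2$ accordingly. If $r_2 = 0$, then $T' = (U_1 \cap T') \perp U_2$, so $U_1$ has rank 1. Since $B(r, U') = \ring$, we have $Fr \cap U' = \ring r$, and hence $U_1 = \ring r$. But this gives $B(r, U') = 2\ring$, a contradiction. By symmetry, both $r_1$ and $r_2$ are nonzero. Then $Q(r_1)$ and $Q(r_2)$ are totally positive integers whose traces add up to $2d$. By the inequality of arithmetic and geometric means, both are equal to 1. Thus $\ring r_1 \perp \ring r_2$ splits $U'$, and $\ring(r_1 - r_2)$ splits $T'$. This contradiction proves the claim.

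By Lemma \ref{coxeter}, $U'$ has a bounded number of roots. So only boundedly many classes $T'$ lead to the same class $U'$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
If $n \geq 400$ or $d \geq 300$, both assertions follow from Lemma \ref{finite} and Propositions \ref{reduction} and \ref{large}. So assume that $n < 400$ and $d < 300$. Then $\rho_0$ is bounded by an absolute constant. A lattice $L$ which passes the test in (1) represents every lattice in $\gen(I_4 \otimes \ring)$. One which passes the test in (2) represents every lattice in $\gen(E_8 \otimes \ring)$. By Proposition \ref{many} and Lemma \ref{components}, we have $\rho(L) \geq \rho_0$ as soon as $D$ exceeds an absolute constant, and then Proposition \ref{reduction} applies. By Hermite's theorem, only finitely many number fields have bounded discriminant.
\end{proof}

We close with two comments on what is left open over $\z$. First, some restriction on $n$ is necessary in Theorem \ref{main}, since $I_1$ is the only basic lattice of rank 1. The statement of Theorem \ref{main}(1) is true for $n = 8$ by \cite{oh}, but our argument gives no criterion set for $3 \leq n \leq 7$ or $9 \leq n \leq 25$. Second, we do not claim that the basic lattices form a minimal criterion set. For $n \geq 26$, however, a minimal one can be extracted from them by a finite computation. Indeed, only finitely many integral lattices are generated by one copy of each member of a given finite set, they can be listed, and Theorem \ref{main} decides whether all of them are $n$-universal.

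\end{document}
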